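\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage{hyperref}

\title[Possible asymptotics of the dimension]{The possible asymptotics of the dimension of spaces of harmonic functions with polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\rd}{\sigma_{\mathrm{rd}}}

\begin{document}

\begin{abstract}
Let $(M^n,g)$, $n\geq3$, be a complete manifold with nonnegative Ricci curvature and asymptotic volume ratio $\alpha$, and let $h_d$ be the dimension of the space of harmonic functions of growth order at most $d$, modulo constants. We prove that $\limsup d^{-n}\sum_{i<d}h_i\leq 2\alpha/(n!\,\omega_n)$, with no assumption on the tangent cones at infinity. We then show that this is the only asymptotic restriction: for $0<\alpha<\omega_n$, every nondecreasing sequence obeying the inequality is, up to $o(d^{n-1})$, the sequence $h_d$ of such a manifold. This determines all possible pairs of lower and upper limits of $d^{1-n}h_d$. We also construct, in every dimension $n\geq3$, a manifold with nonnegative Ricci curvature and maximal volume growth on which every harmonic function with polynomial growth is constant.
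\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a complete noncompact Riemannian manifold with nonnegative Ricci curvature, let $p\in M$, and let $r$ be the distance from $p$. For $d\geq0$ put
$$\mathcal H_d(M)=\{u\mid \Delta u=0,\ u(p)=0,\ |u|\leq C(1+r)^d\text{ for some }C\}$$
and $h_d=h_d(M)=\dim\mathcal H_d(M)$. The asymptotic volume ratio is
$$\alpha=\lim_{R\to\infty}\frac{\Vol(B_p(R))}{R^n}\in[0,\omega_n],$$
where $\omega_n$ is the volume of the Euclidean unit ball. Maximal volume growth means $\alpha>0$.

Colding and Minicozzi \cite{CM97} showed that $h_d$ is finite, as Yau had conjectured. The bound $h_d\leq C(n)d^{n-1}$ of \cite{CM98}, \cite{L97} has the right order, since $h_d(\R^n)\sim\frac{2}{(n-1)!}d^{n-1}$. The volume ratio enters in Theorem 0.26 of \cite{CM98}, which gives
\begin{equation}\label{eq:CM}
h_d\leq C(n)\,\alpha\, d^{n-1}+o(d^{n-1}).
\end{equation}
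For nonnegative sectional curvature, Li and Wang \cite{LW99} found the sharp constant in an averaged form of \eqref{eq:CM}. Huang then proved the following theorem.

\begin{thm}[see \cite{Hu20}, \cite{Hu23}]\label{thm:Huang}
If $\alpha>0$ and the tangent cone at infinity of $M$ is unique, then
$$\lim_{d\to\infty}d^{-n}\sum_{i=1}^dh_{i-1}=\frac{2\alpha}{n!\,\omega_n},\qquad
\lim_{d\to\infty}d^{1-n}h_d=\frac{2\alpha}{(n-1)!\,\omega_n}.$$
\end{thm}

The main theorem of \cite{Hu20} has $\liminf$ in the second formula, and the limit was obtained in \cite{Hu23}. Remark 5.2 of \cite{Hu20} records two questions. Does the theorem hold without uniqueness of the tangent cone? Does maximal volume growth guarantee even one nonconstant harmonic function with polynomial growth? The existence theorems in \cite{D04}, \cite{X16}, \cite{Hu19} all assume uniqueness.

Recent work concerns the comparison $h_d(M)\leq h_d(\R^n)$ for integers $d$. It holds for locally conformally flat manifolds \cite{CL26}, and for three-manifolds with nonnegative sectional curvature and $\alpha>0$ \cite{LWX26}. Two preprints of OpenAI show that it fails in general: \cite{O1} in some even dimension $n\geq8$, and \cite{O2} in dimension three. In \cite{O2}, for $v=\alpha/\omega_3\in(4/9,1)$, $1<c<9v/4$ and each large integer $d$, a metric on $\R^3$ is constructed with $h_d+1\geq c(d+1)^2$. That metric is chosen after $d$, so the behavior of $h_d$ on a fixed manifold is left open, as is the optimality of $9v/4$.

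Our main result describes all possible asymptotic behaviors of $h_d$.

\begin{thm}\label{thm:main}
Let $n\geq3$.
\begin{enumerate}
\item Every complete noncompact manifold $(M^n,g)$ with nonnegative Ricci curvature satisfies
\begin{equation}\label{eq:main}
\limsup_{d\to\infty}d^{-n}\sum_{i=1}^dh_{i-1}\leq\frac{2\alpha}{n!\,\omega_n}.
\end{equation}
\item Conversely, let $0<\alpha<\omega_n$, and let $H_0\leq H_1\leq\cdots$ be nonnegative integers with
\begin{equation}\label{eq:H}
\limsup_{d\to\infty}d^{-n}\sum_{i=1}^dH_{i-1}\leq\frac{2\alpha}{n!\,\omega_n}.
\end{equation}
Then $\R^n$ has a complete smooth metric with nonnegative Ricci curvature and asymptotic volume ratio $\alpha$ such that
$$h_d=H_d+o(d^{n-1}).$$
If \eqref{eq:H} is strict and $H_d\to\infty$, the metric can be chosen so that $h_d=H_d$ for all large integers $d$.
\end{enumerate}
\end{thm}

Thus the upper bound in the first formula of Theorem \ref{thm:Huang} always holds, while the lower bound can fail. The next theorem answers the second question in the negative.

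\begin{thm}\label{thm:Liouville}
Let $n\geq3$ and $0<\alpha<\omega_n$. Then $\R^n$ has a complete smooth metric with nonnegative Ricci curvature and asymptotic volume ratio $\alpha$ such that $\sup_dh_d<\infty$. There is $\alpha_n>0$ such that, for $\alpha\leq\alpha_n$, the metric can be chosen so that every harmonic function with polynomial growth is constant.
\end{thm}

From now on we write
$$m=n-1,\qquad W=\frac{2\alpha}{(n-1)!\,\omega_n}.$$

\begin{cor}\label{cor:pairs}
Let $n\geq3$ and $\alpha>0$, and let $\theta_-\leq\theta_+$ be the lower and upper limits of $h_d/(Wd^{n-1})$ as $d\to\infty$. Then
\begin{equation}\label{eq:pairs}
\theta_-\leq n\theta_+-(n-1)\theta_+^{\frac n{n-1}}.
\end{equation}
For every $\alpha\in(0,\omega_n)$, every pair $0\leq\theta_-\leq\theta_+$ satisfying \eqref{eq:pairs} occurs. In particular,
\begin{equation}\label{eq:limsup}
\limsup_{d\to\infty}\frac{h_d(M)}{h_d(\R^n)}\leq\Bigl(\frac n{n-1}\Bigr)^{n-1}\frac\alpha{\omega_n},
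\end{equation}
and equality is attained for every $\alpha\in(0,\omega_n)$.
\end{cor}

These results extend the earlier ones in three ways. First, by \eqref{eq:pairs}, $\theta_-\geq1$ forces $\theta_-=\theta_+=1$. When the tangent cone is unique, $\theta_-\geq1$ follows from \cite{D04}, \cite{Hu19} and Weyl's law (see \cite[Section 5]{Hu20}), so we recover Theorem \ref{thm:Huang} for $n\geq3$. Second, the rigidity statement \cite[Corollary 1.3]{Hu20} holds without uniqueness: if $\limsup d^{-n}\sum_{i=1}^dh_{i-1}\geq2/n!$, then $\alpha=\omega_n$ and $M$ is Euclidean. Third, $(\frac{n-1}n)^{n-1}$ is the threshold for the Euclidean comparison in high degrees. If $\alpha/\omega_n$ is below it, then $h_d(M)\leq h_d(\R^n)$ for all large $d$. For each value of $\alpha/\omega_n$ strictly between it and $1$, and each $n\geq3$, there is a single manifold on which the comparison fails for infinitely many integers $d$. Our upper bound is uniform in $M$, and it shows that the constant $9v/4$ of \cite{O2} is optimal; see Remark \ref{rem:uniform}.

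We now describe the proofs. Part (1) of Theorem \ref{thm:main} uses the growth of a Gram determinant, as in \cite{LW99} and \cite{Hu20}. The obstacle noted in \cite{Hu20} is that the cone obtained by blowing down depends on $d$. We remove it in Section \ref{s2}, where the heat kernel proof of Weyl's law from \cite{AHT18} is made uniform over all cross sections. The blow-down is carried out in Section \ref{s3}.

The examples are cones whose cross section varies slowly with a fixed volume form, as in Colding and Naber \cite{CN13}. The basic mechanism is the one used in \cite{O2} for finitely many modes on $S^2$. The cross section passes through metrics with a double eigenvalue, and one scalar parameter at each crossing is tuned so that solutions follow the smooth eigenvalue branches. The growth orders then become averages of the degrees on the cones. Section \ref{s4} constructs the crossings in all dimensions.

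Two further things are needed: infinitely many modes must be controlled on one manifold, and we must show that there are no harmonic functions besides the expected ones. Both are done in Section \ref{s5}. There we construct \emph{decaying} harmonic functions on exterior domains, all at once, by a contraction argument. Their Wronskians with entire harmonic functions determine $h_d$ exactly. In Section \ref{s6} we choose the order of the crossings. For Theorem \ref{thm:Liouville} the modes are sent to higher and higher frequencies. A similar idea underlies counterexamples to Floquet theory for abstract parabolic equations, see \cite{EKZ13}.

\section{A uniform Weyl law for tangent cones at infinity}\label{s2}

Fix $n\geq3$ and $\alpha>0$. Let $\mathscr X$ be the class of $\RCD(m-1,m)$ spaces $(X,d_X,\mathcal H^m)$, with the Hausdorff measure as reference measure, such that $\mathcal H^m(X)=n\alpha$. These spaces have diameter at most $\pi$. If $M$ has asymptotic volume ratio $\alpha$, every tangent cone at infinity is a cone $C(X)$ with $X\in\mathscr X$, and the rescaled volume measures converge to $r^m\,dr\otimes\mathcal H^m$. This follows from \cite{CC96}, \cite{CC97}, \cite{Ke15}; see \cite[Section 2]{Hu20}.

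Let $0=\lambda_0(X)<\lambda_1(X)\leq\cdots$ be the eigenvalues of $X$, and define $\gamma_i(X)\geq0$ by
$$\gamma_i(X)(\gamma_i(X)+n-2)=\lambda_i(X).$$

We use the following facts about $\RCD(0,m)$ spaces with reference measure $\mathcal H^m$. We write $\mathsf p$ for the heat kernel.
\begin{enumerate}
\item[(a)] If the unit balls at the base points have volume bounded below, a sequence of such spaces subconverges in the pointed measured Gromov--Hausdorff sense to a space of the same kind \cite{DG18}.
\item[(b)] The ratio $\mathcal H^m(B_x(r))/(\omega_mr^m)$ is nonincreasing in $r$ and at most $1$. It tends to $1$ as $r\to0$ for almost every $x$. If it equals $1$ for some $x$ and all $r$, the space is $\R^m$ \cite{DG18}.
\item[(c)] Under the convergence in (a), $\mathsf p_l(x_l,x_l,t)\to\mathsf p(x,x,t)$ whenever $x_l\to x$ \cite[Theorem 3.3]{AHT18}.
\item[(d)] $\mathsf p(x,x,t)\leq C(m)/\mathcal H^m(B_x(\sqrt t))$ \cite{JLZ16}.
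\end{enumerate}

\begin{prop}\label{prop:Weyl}
As $i\to\infty$, $\gamma_i(X)/(i/W)^{1/m}\to1$ uniformly for $X\in\mathscr X$.
\end{prop}

\begin{proof}
Let $N_X$ be the eigenvalue counting function. It suffices to show that, for any $X_l\in\mathscr X$ and $\Lambda_l\to\infty$, we have $\Lambda_l^{-m/2}N_{X_l}(\Lambda_l)\to W$ along a subsequence. By (a) we may assume $X_l\to X\in\mathscr X$. Fix $t>0$ and put $t_l=t/\Lambda_l$.

Let $x\in X$ be a point at which the ratio in (b) tends to $1$, and let $X_l\ni x_l\to x$. For all $R,r>0$, monotonicity gives
$$\liminf_{l\to\infty}\frac{\mathcal H^m(B_{x_l}(R\sqrt{t_l}))}{\omega_m(R\sqrt{t_l})^m}\geq\frac{\mathcal H^m(B_x(r))}{\omega_mr^m}.$$
Let $r\to0$. By (a) and (b), the spaces $(X_l,t_l^{-1/2}d_{X_l},x_l)$ converge to $\R^m$. By (c),
$$t_l^{m/2}\mathsf p_l(x_l,x_l,t_l)\to(4\pi)^{-m/2}.$$
By (b) and (d), the left side is bounded by $C(m,\alpha)$ for every $x_l\in X_l$, once $t_l\leq1$.

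Realize the convergence $X_l\to X$ in one compact metric space, and apply Skorokhod's representation theorem to the normalized measures. Dominated convergence then gives
$$\Lambda_l^{-m/2}\sum_ie^{-t\lambda_i(X_l)/\Lambda_l}=\Lambda_l^{-m/2}\int_{X_l}\mathsf p_l(x,x,t_l)\,d\mathcal H^m\to n\alpha(4\pi t)^{-m/2}.$$
This holds for every $t>0$. By the continuity theorem for Laplace transforms \cite[XIII.1]{F71},
$$\Lambda_l^{-m/2}N_{X_l}(\Lambda_l)\to\frac{n\alpha}{(4\pi)^{m/2}\Gamma(\frac m2+1)}=\frac{n\alpha\,\omega_m}{(2\pi)^m}=W.$$
The last equality is the identity $n!\,\omega_n\omega_{n-1}=2(2\pi)^{n-1}$.
\end{proof}

\section{Blowing down}\label{s3}

Let $d_i\in\mathbb N\cup\{\infty\}$ be the least integer $d$ with $h_d\geq i$. Then, for integers $d$,
\begin{equation}\label{eq:Sigma}
\sum_{i=1}^dh_{i-1}=\sum_{i\geq1}(d-d_i)_+=\sum_{i=1}^{h_d}(d-d_i).
\end{equation}

\begin{lem}\label{lem:det}
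Suppose $\alpha>0$ and $d_k<\infty$. Then there is $X\in\mathscr X$ with $\sum_{i=1}^k\gamma_i(X)\leq\sum_{i=1}^kd_i$.
\end{lem}

\begin{proof}
Choose linearly independent $u_i\in\mathcal H_{d_i}(M)$, $1\leq i\leq k$, and put
$$D(R)=\det\Bigl(\int_{B_p(R)}u_iu_j\Bigr),\qquad s=nk+2\sum_{i=1}^kd_i.$$
By unique continuation and Hadamard's inequality, $0<D(R)\leq CR^s$ for $R\geq1$. Hence there are $R_l\to\infty$ with $D(2R_l)/D(R_l)\leq2^s+o(1)$. We may assume that $(M,R_l^{-2}g,p)$ converges to a cone $C(X)$.

In the rescaled metric, take a basis of $\mathrm{span}\{u_i\}$ that is orthonormal in $L^2(B(1))$ and orthogonal in $L^2(B(2))$. Its squared norms on $B(2)$ are at least $1$ and have product at most $2^s+o(1)$, so they are bounded. By the mean value inequality \cite{LS84} and the gradient estimate \cite{CY75}, the basis subconverges locally uniformly to functions $v_1,\dots,v_k$ on $B(2)\subset C(X)$. These are harmonic \cite{Ho11}, vanish at the vertex, are orthonormal in $L^2(B(1))$, and satisfy $\prod_i\int_{B(2)}v_i^2\leq2^s$.

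By \cite[Theorem 3.1]{Hu20}, each $v$ in their span has a locally uniformly convergent expansion $\sum_{j\geq1}c_jr^{\gamma_j(X)}\varphi_j$ in orthogonal eigenfunctions of $X$. With a suitable normalization of $\varphi_j$,
$$\int_{B(1)}v^2=\sum_{j\geq1}c_j^2,\qquad\int_{B(2)}v^2=\sum_{j\geq1}2^{n+2\gamma_j(X)}c_j^2.$$
By the min-max principle, the $i$-th smallest eigenvalue of the matrix $(\int_{B(2)}v_av_b)$ is at least $2^{n+2\gamma_i(X)}$. By Hadamard's inequality its determinant is at most $2^s$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
If $\alpha=0$, use \eqref{eq:CM}. Let $\alpha>0$ and $0<\epsilon<1$. Lemma \ref{lem:det} and Proposition \ref{prop:Weyl} give $C=C(n,\alpha,\epsilon)$ with
$$\sum_{i=1}^kd_i\geq(1-\epsilon)\frac mnW^{-1/m}k^{n/m}-C\qquad\text{for all }k.$$
By \eqref{eq:Sigma},
\begin{equation}\label{eq:uniform}
\sum_{i=1}^dh_{i-1}\leq C+\max_{k\geq0}\Bigl(kd-(1-\epsilon)\frac mnW^{-1/m}k^{n/m}\Bigr)\leq C+\frac{Wd^n}{n(1-\epsilon)^m}.
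\end{equation}
Let $d\to\infty$ and then $\epsilon\to0$.
\end{proof}

\section{Eigenvalue crossings on spheres}\label{s4}

In Sections \ref{s4} and \ref{s5} we fix $\alpha\in(0,\omega_n)$ and put $a=(\alpha/\omega_n)^{1/m}\in(0,1)$. Let $S=S^m$, with unit round metric $\rd$. Let $\mathcal U$ be the set of smooth metrics on $S$ that can be joined to $\rd$ by a smooth path of metrics $\sigma$ satisfying
$$\Ric_\sigma>(m-1)a^2\Bigl(\frac{\Vol(\rd)}{\Vol(\sigma)}\Bigr)^{2/m}\sigma.$$
This condition is open, and invariant under scaling and diffeomorphisms.

Call a metric \emph{normalized} if it has the volume form of $\rd$. Any metric can be normalized by scaling it and pulling it back by Moser's diffeomorphism \cite{M65}. If the vector field in Moser's construction is obtained from the Poisson equation of $\rd$, this operation is smooth in parameters and fixes normalized metrics. A normalized $\sigma\in\mathcal U$ has $\Ric_\sigma>(m-1)a^2\sigma$, so
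\begin{equation}\label{eq:inX}
(S,a^2\sigma)\in\mathscr X.
\end{equation}
Metrics with simple spectrum are dense \cite{U76}, \cite{BU83}. Fix a normalized $\sigma_*\in\mathcal U$ with simple spectrum.

\begin{lem}\label{lem:gaps}
There is $j_0=j_0(n,\alpha)\geq1$ such that, for every $j\geq j_0$, some $\sigma\in\mathcal U$ has $\lambda_j(\sigma)=\lambda_{j+1}(\sigma)$. There is $\alpha_n>0$ such that we may take $j_0=1$ when $\alpha\leq\alpha_n$.
\end{lem}

\begin{proof}
Consider the ellipsoids of revolution
$$\sigma^t=(\cos^2\vartheta+t^2\sin^2\vartheta)\,d\vartheta^2+\sin^2\vartheta\,g_{S^{m-1}},\qquad1\leq t\leq t_1,$$
where $t_1>1$ is such that they all lie in $\mathcal U$. Suppose that $j\geq1$ and $\lambda_j(\sigma^t)<\lambda_{j+1}(\sigma^t)$ for all these $t$. The sums $E_t$ of the eigenspaces for $\lambda_0,\dots,\lambda_j$ form a continuous family of representations of $O(m)$, so they are all isomorphic.

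The space $E_1$ consists of the spherical harmonics of degree at most $l$, for some $l\geq1$. Therefore the invariant subspace of $E_{t_1}$ has dimension $l+1$. Also, $E_{t_1}$ contains a nonzero function on which $-\Delta_{S^{m-1}}$ acts by $l(l+m-2)$. Since $\sin\vartheta\leq1$, its Rayleigh quotient is at least $l^2$, and so $\lambda_j(\sigma^{t_1})\geq l^2$. We reach a contradiction if there is an $(l+2)$-dimensional space of invariant functions with Rayleigh quotients less than $l^2$.

A meridian of $\sigma^{t_1}$ has length greater than $\pi$. Take a closed subinterval of length $\ell>\pi$ that avoids the poles. Let $v$ range over the span of its first $l+2$ Dirichlet sine functions in arc length. The functions $v\sin^{-(m-1)/2}\vartheta$ have Rayleigh quotients at most $((l+2)\pi/\ell)^2+C$, with $C$ independent of $l$. This is less than $l^2$ for large $l$, which proves the first assertion.

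For the second, take $t_1=3\pi2^{m/4}$. Ellipsoids have positive curvature, so the whole path lies in $\mathcal U$ if $\alpha$ is small enough. The arc $\pi/4\leq\vartheta\leq3\pi/4$ has length at least $t_1$. The span of its first $l+2$ sine functions has Rayleigh quotients at most $2^{(m-1)/2}((l+2)\pi/t_1)^2$. This is less than $l^2$ for every $l\geq1$.
\end{proof}

We recall the first variation of a multiple eigenvalue; see \cite{Ka76}, \cite{BU83}. Let $\lambda>0$ be an eigenvalue of $\sigma$, with eigenspace $E$. In a smooth finite-dimensional family of metrics through $\sigma$, the eigenvalues near $\lambda$ are those of a smooth family $A$ of symmetric endomorphisms of $E$. This \emph{cluster matrix} represents the Laplacian in a smooth orthonormal frame of the spectral subspace. At $\sigma$ it equals $\lambda I$, and its derivative in the direction $\dot\sigma$ is the form
\begin{gather*}
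\dot A(\varphi,\psi)=-\int_S\langle\dot\sigma,Q(\varphi,\psi)\rangle,\\
Q(\varphi,\psi)=d\varphi\odot d\psi-\tfrac12\bigl(\langle d\varphi,d\psi\rangle-\lambda\varphi\psi\bigr)\sigma,
\end{gather*}
where $\xi\odot\eta=\frac12(\xi\otimes\eta+\eta\otimes\xi)$.

\begin{lem}\label{lem:var}
The space of forms $\dot A$ contains $(\varphi,\psi)\mapsto\varphi(x)\psi(x)$ for every $x\in S$. Its restriction to any two-dimensional subspace of $E$ consists of all symmetric forms.
\end{lem}

\begin{proof}
We have $\mathrm{tr}\,Q(\varphi,\psi)=(\lambda-\frac{m-2}4\Delta)(\varphi\psi)$, and $\lambda-\frac{m-2}4\Delta$ is invertible on $C^\infty(S)$. So conformal variations give all forms $\int f\varphi\psi$ with $f$ smooth. A finite-dimensional space is closed, and the first assertion follows.

For the second, we need $\varphi^2,\varphi\psi,\psi^2$ to be linearly independent when $\varphi,\psi$ are. Otherwise $(\varphi,\psi)$ takes values in a union of two lines through $0$. Then a nontrivial linear combination of $\varphi,\psi$ vanishes on an open set, contrary to unique continuation.
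\end{proof}

\begin{defn}
Let $1\leq j<N$. An \emph{$N$-loop of type $j$} is a smooth family $\sigma(\tau)$, $\tau\in\R$, of normalized metrics in $\mathcal U$ with the following properties.
\begin{enumerate}
\item $\sigma(\tau)=\sigma_*$ for $\tau\notin[\frac13,\frac23]$, and $\lambda_N<\lambda_{N+1}$ for all $\tau$.
\item The first $N$ positive eigenvalues, and corresponding orthonormal eigenfunctions, can be arranged in smooth branches.
\item These eigenvalues are distinct, except that at $\tau=\frac12$ the branches in positions $j$ and $j+1$ meet, with different derivatives.
\end{enumerate}
The constant family $\sigma_*$ also counts as an $N$-loop, for every $N\geq1$.
\end{defn}

A loop of type $j$ thus exchanges the positions $j$ and $j+1$.

\begin{prop}\label{prop:loops}
There is an $N$-loop of type $j$ whenever $j_0\leq j<N$.
\end{prop}

Steps 2 and 3 below, including the use of nodal sets, are the higher-dimensional versions of arguments given in \cite[Section 2]{O2} for conformal metrics on $S^2$.

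\begin{proof}
\emph{Step 1: an eigenvalue of multiplicity exactly two.}
Take $\sigma$ from Lemma \ref{lem:gaps}. Let $\lambda=\lambda_j$ occupy exactly the positions $j-k_-,\dots,j+1+k_+$. Choose $k_-+k_+$ points whose evaluation functionals on $E$ are independent. By Lemma \ref{lem:var}, a signed sum of their squares gives a direction $\dot\sigma_0$ for which $\dot A$ has $k_-$ negative eigenvalues, $k_+$ positive eigenvalues and a two-dimensional kernel. Choose $\dot\sigma_1,\dot\sigma_2$ whose forms restrict to a basis of the trace-free symmetric forms on this kernel.

For the metrics $\sigma+\epsilon(\dot\sigma_0+y_1\dot\sigma_1+y_2\dot\sigma_2)$, the matrix $(A-\lambda I)/\epsilon$ is smooth up to $\epsilon=0$. Its two eigenvalues near zero are those of a smooth symmetric $2\times2$ matrix. The trace-free part of that matrix vanishes at $(\epsilon,y)=(0,0)$, and has invertible derivative in $y$ there. The implicit function theorem gives, for small $\epsilon>0$, a metric in $\mathcal U$ with
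\begin{equation}\label{eq:double}
\lambda_{j-1}<\lambda_j=\lambda_{j+1}<\lambda_{j+2}.
\end{equation}

\emph{Step 2: splitting the other eigenvalues.}
Let $\sigma$ satisfy \eqref{eq:double}, and let $\varphi,\psi$ be an orthonormal basis for $\lambda=\lambda_j$. Let $\tilde\varphi,\tilde\psi$ be orthonormal eigenfunctions for another eigenvalue $\tilde\lambda$. Put
$$\mathcal P=\mathrm{span}\{Q(\varphi,\psi),\ Q(\varphi,\varphi)-Q(\psi,\psi)\},$$
and define $\tilde Q$ and $\tilde{\mathcal P}$ in the same way from $\tilde\lambda,\tilde\varphi,\tilde\psi$. Both spaces have dimension two by Lemma \ref{lem:var}. We claim that $\mathcal P\neq\tilde{\mathcal P}$.

First, for eigenfunctions $\xi,\eta$ of $\lambda$ and $\tilde\xi,\tilde\eta$ of $\tilde\lambda$,
\begin{equation}\label{eq:QQ}
Q(\xi,\eta)=\tilde Q(\tilde\xi,\tilde\eta)\quad\Longrightarrow\quad\lambda\xi\eta=\tilde\lambda\tilde\xi\tilde\eta.
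\end{equation}
For $m=2$, take the trace. For $m\geq3$, the quadratic form $d\xi\odot d\eta-d\tilde\xi\odot d\tilde\eta$ is pointwise a multiple of $\sigma$, and it vanishes on $\ker d\xi\cap\ker d\tilde\xi\neq0$. So it is zero, and \eqref{eq:QQ} follows from the formula for $Q$.

Suppose $\mathcal P=\tilde{\mathcal P}$. After rotating the basis $\varphi,\psi$, the tensor $\tilde Q(\tilde\varphi,\tilde\psi)$ is a multiple of $Q(\varphi,\psi)$. A trace-free quadratic form in two variables is a product of real linear forms, so \eqref{eq:QQ} gives
$$\tilde\varphi\tilde\psi=c_1\varphi\psi,\qquad\tilde\varphi^2-\tilde\psi^2=c_2(\varphi^2-\psi^2)+c_3\varphi\psi,\qquad c_1c_2\neq0.$$
Exchanging $\varphi$ and $\psi$ if necessary, assume $c_2>0$. Now $\varphi$ vanishes exactly where $\varphi\psi=0$ and $\varphi^2-\psi^2\leq0$, and likewise for $\tilde\varphi$. Hence $\varphi$ and $\tilde\varphi$ have the same zero set. Both $\lambda$ and $\tilde\lambda$ are then the first Dirichlet eigenvalue of a common nodal domain. This contradiction proves the claim.

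Choose $\dot\sigma$ that is $L^2$-orthogonal to $\mathcal P$ but not to $\tilde{\mathcal P}$. By Lemma \ref{lem:var} and the implicit function theorem, there is a curve of metrics tangent to $\dot\sigma$ along which \eqref{eq:double} persists. The cluster matrix of $\tilde\lambda$ has nonscalar derivative along this curve, so that cluster splits into smaller ones. After finitely many such perturbations, $\lambda_j=\lambda_{j+1}$ is the only coincidence among $\lambda_1,\dots,\lambda_{N+1}$.

\emph{Step 3: the set $\mathcal U_N=\{\sigma\in\mathcal U\mid\lambda_1<\dots<\lambda_{N+1}\}$ is connected by smooth paths.}
Join two of its elements by a smooth path $\sigma(\tau)$, $0\leq\tau\leq1$, in $\mathcal U$. Consider the triples $(\tau,\varphi,\psi)$, where $\varphi,\psi$ are orthonormal eigenfunctions of $\sigma(\tau)$ with a common eigenvalue at most $\lambda_N$. They form a compact set. By Lemma \ref{lem:var}, there is a finite-dimensional space $\mathcal Y$ of symmetric tensors on which
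$$\dot\sigma\mapsto\bigl(\dot A(\varphi,\psi),\ \dot A(\varphi,\varphi)-\dot A(\psi,\psi)\bigr)\in\R^2$$
is surjective for every such triple. By compactness the same holds for the metrics $\sigma(\tau)+y$ with $y\in\mathcal Y$ small.

For $i\leq N$ and $i'>i$, consider the set of $(\tau,y)$ at which one eigenvalue occupies exactly the positions $i,\dots,i'$. Near each of its points, this set lies in the submanifold $\{A_{12}=0,\ A_{11}=A_{22}\}$, which has dimension $\dim\mathcal Y-1$. So its projection to $\mathcal Y$ has measure zero. For almost every small $y$, the path $\sigma(\tau)+y$ therefore lies in $\mathcal U_N$. Short segments join its ends to the given metrics.

\emph{Step 4: the loop.}
Through the metric of Step 2, take a short segment with $\dot A=\mathrm{diag}(1,-1)$ on the double eigenspace. Its cluster matrix is $\lambda I+tA_1(t)$, where $A_1$ is smooth and has distinct eigenvalues. So the two branches are smooth and cross transversally. The ends of the segment lie in $\mathcal U_N$, and Step 3 joins them to $\sigma_*$. Reparametrize the resulting path so that it is smooth, keeping nonzero speed at the crossing, and normalize it.
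\end{proof}

For each $N$ we fix one $N$-loop of each type $j$, $j_0\leq j<N$. From now on an $N$-loop means one of these or the constant loop.

\section{Harmonic functions on slowly varying cones}\label{s5}

In this section a prime denotes $\partial_s$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(S)$ with the round measure.

\subsection{The metrics}
An \emph{itinerary} consists of an integer $k_0$, a nondecreasing unbounded sequence of positive integers $(N_k)_{k\geq k_0}$, and an $N_k$-loop for each $k\geq k_0$. Put
$$I_k=[k^3,(k+1)^3],\qquad T_k=|I_k|\sim3k^2.$$
Let $s_k$ be the midpoint of $I_k$, and let $J_k$ be the concentric interval of length $\frac32T_k$.

Define metrics $\bar\sigma_s$ by running the $k$-th loop on $I_k$, with $\tau=(s-k^3)/T_k$. On $I_{k_0-1}$ run in the same way a fixed path of normalized metrics in $\mathcal U$, equal to $\rd$ for $\tau\leq\frac13$ and to $\sigma_*$ for $\tau\geq\frac23$. For smaller $s$ put $\bar\sigma_s=\rd$.

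\emph{Convention on constants.} In estimates on $I_k$ or $J_k$ we write $T=T_k$ and $N=N_k$. The positive constants $C$ and $c$ depend only on the data fixed independently of the itinerary, and on an upper bound for $N_{k+1}$. This is possible because there are finitely many $N$-loops for each $N$. We shall require finitely many times that $k$ be large in terms of such constants. In particular, we require $C\leq T^{1/100}$ for each $C$ that occurs. These requirements define a function $k_*$, and we call the itinerary \emph{slow} if
$$k\geq k_*(N_{k+1})\qquad\text{for all }k\geq k_0-1.$$
In the rest of this section the itinerary is slow. In particular, $\bar\sigma_s=\sigma_*$ on $J_k\setminus I_k$ for $k\geq k_0$.

We perturb $\bar\sigma_s$ near each crossing. Fix a smooth $\chi:\R\to[0,1]$ supported in $[-1,1]$ with $\chi(0)=1$. For numbers $q_k$, with $q_k=0$ if the $k$-th loop is constant, put
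$$y(s)=\sum_{k\geq k_0}q_k\chi_k(s),\qquad\chi_k(s)=\chi\bigl((s-s_k)/T_k^{1/2}\bigr).$$
On a nonconstant loop, let $e,\tilde e$ be the two crossing branches of eigenfunctions. Let $B$ be the trace-free part of $de\odot d\tilde e$, viewed as an endomorphism. Elsewhere put $B=0$. The metrics
$$\sigma_s=\bar\sigma_s\bigl(\exp(-y(s)B)\,\cdot,\cdot\bigr)$$
are normalized. Write $L=-\Delta_{\sigma_s}$ and $\bar L=-\Delta_{\bar\sigma_s}$. As an operator $H^2(S)\to L^2(S)$, $L$ is a smooth function of $(\tau,y)$, and
$$L=\bar L+yK+O(y^2),\qquad K=-\mathrm{div}(B\nabla\,\cdot\,).$$
Since $m\geq2$, we have $|B|^2\geq\frac12|de|^2|d\tilde e|^2$. By unique continuation, $de$ and $d\tilde e$ are nonzero on dense open sets. Hence
\begin{equation}\label{eq:coupling}
\langle Ke,\tilde e\rangle=\int_S|B|^2\geq c.
\end{equation}

Fix, independently of the itinerary, a smooth concave function $w$ with $w(s)=s$ for $s\leq0$ and $w'(s)=a+s^{-1/4}$ for large $s$. Define
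\begin{equation}\label{eq:g}
g=e^{2w(s)}(ds^2+\sigma_s)\qquad\text{on }\R\times S.
\end{equation}
With $r=\int_{-\infty}^se^w$ we have $g=dr^2+e^{2w}\sigma_s$, $ar\leq e^w\leq r$, and $e^w/r\to a$. The metric is Euclidean for $s\leq0$. It therefore extends to a complete smooth metric on $\R^n$, with $r$ the distance from the origin $p$. Its asymptotic volume ratio is $a^m\omega_n=\alpha$.

\begin{lem}\label{lem:Ricci}
If $|q_k|\leq T_k^{-1/2}$ for all $k$, then $\Ric_g\geq0$.
\end{lem}

\begin{proof}
The endomorphism $P=\frac12\sigma_s^{-1}\sigma_s'$ is trace-free, and the level sets of $r$ have shape operator $e^{-w}(w'I+P)$. By the Riccati, Codazzi and Gauss equations, the radial, mixed and tangential blocks of $e^{2w}\Ric_g$ in a $g$-orthonormal frame are
\begin{gather*}
-mw''-|P|^2,\qquad\mathrm{div}_{\sigma_s}P,\\
\Ric_{\sigma_s}-\bigl(w''+(m-1)w'^2\bigr)I-P'-(m-1)w'P.
\end{gather*}
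For $s\leq(k_0-1)^3$ we have $P=0$, $\sigma_s=\rd$, $w''\leq0$ and $0<w'\leq1$, so $\Ric_g\geq0$.

On $I_k$, $k\geq k_0-1$, we have $|P|+|\nabla P|+|P'|\leq C/T$ and $\Ric_{\bar\sigma_s}\geq(m-1)a^2+c$. Since $k$ is large, the tangential block is at least $c/2$. The mixed block is at most $C/T$. The radial block is at least $cT^{-15/8}-CT^{-2}$, because $-w''=\frac14s^{-5/4}$. So the matrix is positive definite for large $T$.
\end{proof}

A function $u$ is harmonic for \eqref{eq:g} if and only if $u''+(m-1)w'u'=Lu$. For $U=e^{(m-1)w/2}u$ this reads
\begin{equation}\label{eq:U}
U''=(L+V)U,\qquad V=\tfrac{(m-1)^2}4w'^2+\tfrac{m-1}2w''.
\end{equation}
Put $\kappa=(m-1)a/2>0$. Then $V\to\kappa^2$, and on $J_k$ we have $V\geq\kappa^2$ and $|V'|\leq C/T$.

Let $t_i$ be the left endpoint of the first $I_k$ with $N_k\geq i$. For $s\geq t_i$, let $e_i(s)$ be the smooth branch of unit eigenfunctions of $\bar L$ that starts as the $i$-th eigenfunction of $\sigma_*$. Let $\nu_i(s)$ be its eigenvalue. Extend both as constants for $s\leq t_i$, and put
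$$\mu_i=(\nu_i+V)^{1/2}.$$
On $J_k$, the numbers $\nu_1,\dots,\nu_N$ are the first $N$ positive eigenvalues of $\bar L$ in some order. For $i\leq N$ we have $\kappa\leq\mu_i\leq C$, and $\mu_i'$, $e_i'$, $e_i''$ and their spatial derivatives up to order two are bounded by $C/T$. Let $\Pi$ be the orthogonal projection onto $\mathrm{span}\{e_1,\dots,e_N\}$.

\subsection{Decaying solutions}

\begin{prop}\label{prop:decay}
There are numbers $|q_k|\leq T_k^{-1/2}$ such that, for every $i\geq1$, equation \eqref{eq:U} has a solution $Y_i\in H^2_{\mathrm{loc}}([t_i,\infty)\times S)$ with the following property. There is a function $\phi_i(s)=\int_{t_i}^s(\mu_i+\beta_i)$ such that, on every $I_k$ with $N_k\geq i$,
\begin{equation}\label{eq:Y}
|\beta_i|+\|e^{\phi_i}Y_i-e_i\|+\|e^{\phi_i}Y_i'+\mu_ie_i\|\leq CT^{-1/8}.
\end{equation}
\end{prop}

We look for $Y_i=e^{-\phi_i}(e_i+z_i)$. In this subsection, all functions on cylinders have mean zero on each slice $\{s\}\times S$. The unknown is $x=(y,(\beta_i,z_i)_i)$. Substitution turns \eqref{eq:U} into
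\begin{equation}\label{eq:system}
\mathcal D_ix+\mathcal E_i+\mathcal R_i(x)=0,
\end{equation}
where
\begin{align*}
\mathcal D_ix&=z_i''-2\mu_iz_i'-(\bar L-\nu_i)z_i+(2\mu_i\beta_i-\beta_i')e_i-yKe_i,\\
\mathcal E_i&=e_i''-2\mu_ie_i'-\mu_i'e_i,\\
\mathcal R_i(x)&=-\mu_i'z_i-2\beta_i(e_i'+z_i')+(2\mu_i\beta_i-\beta_i')z_i+\beta_i^2(e_i+z_i)\\
&\qquad-(L-\bar L)z_i-(L-\bar L-yK)e_i.
\end{align*}
For $J=I_k$ or $J=J_k$, put $\|f\|_J=\max_{i\leq N}\|f_i\|_{L^2(J\times S)}$ and
\begin{align*}
|x|_J={}&\|y\|_{L^2(J)}+T^{1/4}\|y\|_{L^\infty(J)}+\max_{i\leq N}\|\beta_i\|_{H^1(J)}\\
&+\max_{i\leq N}\Bigl(T^{-1/2}\|z_i\|_{H^2(J\times S)}+T^{-1/4}\sup_J\bigl(\|z_i\|+\|z_i'\|\bigr)\Bigr).
\end{align*}
We first invert the linear operator $\mathcal D=(\mathcal D_i)$ approximately on one interval.

\begin{lem}\label{lem:inverse}
There is a linear map $G_k$ taking $f=(f_i)_{i\leq N}\in L^2(J_k\times S)^N$ to $x=(y,(\beta_i,z_i)_{i\leq N})$, where $y$ is a multiple of $\chi_k$ and vanishes if the loop is constant, such that
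$$|x|_{J_k}\leq C\|f\|_{J_k},\qquad\|\mathcal Dx-f\|_{J_k}\leq CT^{-1/2}\|f\|_{J_k}.$$
Here $C$ depends on the itinerary only through $N_k$.
\end{lem}

\begin{proof}
Write $J=J_k$. All the steps are linear in $f$, and we assume $\|f\|_J=1$.

For distinct $i,l\leq N$ put $\delta_{il}=\mu_i-\mu_l=(\nu_i-\nu_l)/(\mu_i+\mu_l)$. If the branches $i,l$ do not cross in $J$, then $|\delta_{il}|\geq c$. If they cross, then $\delta_{il}$ changes sign at $s_k$, and
\begin{equation}\label{eq:delta}
c|s-s_k|/T\leq|\delta_{il}(s)|\leq C|s-s_k|/T\qquad\text{on }J.
\end{equation}

\emph{Step 1: the choice of $y$.}
On a nonconstant loop there is exactly one ordered pair $(i,l)$ for which $\delta_{il}$ passes from negative to positive. For this pair put $\omega(s)=\exp(-\int_{s_k}^s\delta_{il})$. By \eqref{eq:delta},
$$e^{-C(s-s_k)^2/T}\leq\omega(s)\leq e^{-c(s-s_k)^2/T}.$$
Hence $|\int_J\omega\langle f_i,e_l\rangle|\leq CT^{1/4}$. By \eqref{eq:coupling}, $|\int_J\omega\chi_k\langle Ke_i,e_l\rangle|\geq cT^{1/2}$. So there is a unique $y=q\chi_k$ with
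\begin{equation}\label{eq:solv}
\int_J\omega\,\langle f_i+yKe_i,e_l\rangle\,ds=0.
\end{equation}
It satisfies $|q|\leq CT^{-1/4}$ and $\|y\|_{L^2}\leq C$. On a constant loop take $y=0$.

Now let $i\leq N$ be arbitrary, and put $\tilde f=f_i+yKe_i$. Then $\|\tilde f\|_{L^2(J\times S)}\leq C$. We treat the components of $\tilde f$ separately.

\emph{Step 2: the high modes.}
Let $\Lambda=1+\sup_J\lambda_N(\bar\sigma_s)$. Since $\lambda_N<\lambda_{N+1}$, we have $\bar L+\Lambda\Pi-\nu_i\geq c(1+\bar L)$ on functions of mean zero. Consider
$$\hat z''-2\mu_i\hat z'-(\bar L+\Lambda\Pi-\nu_i)\hat z=(1-\Pi)\tilde f,\qquad\hat z|_{\partial J\times S}=0.$$
The associated bilinear form is coercive on $H^1_0$, because $\int2\mu_i\langle\hat z',\hat z\rangle=-\int\mu_i'\|\hat z\|^2$ and $|\mu_i'|\leq C/T$. The Lax--Milgram theorem gives a solution with $\|\hat z\|_{H^1}\leq C$. Summing the local elliptic estimates over intervals of unit length gives $\|\hat z\|_{H^2(J\times S)}\leq C$. Hence $\sup_J(\|\hat z\|+\|\hat z'\|)\leq C$.

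For $l\leq N$, the function $\xi=\langle\hat z,e_l\rangle$ vanishes on $\partial J$ and satisfies
$$|\xi''-2\mu_i\xi'-(\nu_l+\Lambda-\nu_i)\xi|\leq CT^{-1}(\|\hat z\|+\|\hat z'\|).$$
The same coercivity gives $\|\xi\|_{L^2}\leq C/T$. So the added term $\Lambda\Pi\hat z$ has $L^2$ norm at most $C/T$.

\emph{Step 3: the mode $e_i$.}
Solve $2\mu_i\beta_i-\beta_i'=\langle\tilde f,e_i\rangle$ with $\beta_i=0$ at the right end of $J$. Since $\mu_i\geq\kappa$, we get $\|\beta_i\|_{H^1(J)}\leq C$.

\emph{Step 4: the modes $e_l$ with $l\leq N$, $l\neq i$.}
We solve
$$\eta'-\delta_{il}\eta=\langle\tilde f,e_l\rangle$$
by variation of constants, with kernel $\exp\int_t^s\delta_{il}$. There are three cases.
\begin{itemize}
\item If $\delta_{il}\leq-c$, start from $\eta=0$ at the left end. If $\delta_{il}\geq c$, start from $\eta=0$ at the right end.
\item If $\delta_{il}$ passes from positive to negative, start from $\eta(s_k)=0$ and integrate in both directions.
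\item If $\delta_{il}$ passes from negative to positive, start from $\eta=0$ at both ends and integrate toward $s_k$. The two values at $s_k$ agree by \eqref{eq:solv}.
\end{itemize}
In the first case the kernel is at most $e^{-c|s-t|}$. In the other two it is at most $e^{-c(s-t)^2/T}$, by \eqref{eq:delta}. Young's inequality gives $\|\eta\|_{L^2}\leq CT^{1/2}$ and $\|\eta\|_{L^\infty}\leq CT^{1/4}$.

Next solve $\xi_l'-(\mu_i+\mu_l)\xi_l=\eta$ with $\xi_l=0$ at the right end. Then
$$\|\xi_l\|_{H^2(J)}\leq CT^{1/2},\qquad\|\xi_l\|_{C^1(J)}\leq CT^{1/4}.$$
Composing the two first-order equations gives
$$\xi_l''-2\mu_i\xi_l'-(\nu_l-\nu_i)\xi_l=\langle\tilde f,e_l\rangle+(\mu_i+\mu_l)'\xi_l.$$

Finally put $z_i=\hat z+\sum_{l\neq i}\xi_le_l$. The estimates above give $|x|_J\leq C$. The difference $\mathcal D_ix-f_i$ consists of $\Lambda\Pi\hat z$ and of terms in which $\xi_l$ or $\xi_l'$ is multiplied by one of $(\mu_i+\mu_l)'$, $e_l'$, $e_l''$. Its $L^2$ norm is therefore at most $CT^{-1/2}$.
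\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
Let $\mathscr B$ be the Banach space of sequences $f=(f_i)_{i\geq1}$, with $f_i$ defined on $[t_i,\infty)\times S$, such that
$$\|f\|_*=\sup_{k\geq k_0}T_k^{3/8}\|f\|_{I_k}<\infty.$$
Choose cutoff functions $\zeta_k$, supported in the interior of $J_k$ and equal to $1$ on $I_k$, with $|\zeta_k'|+|\zeta_k''|\leq C/T$. Put
$$Gf=\sum_{k\geq k_0}\zeta_k\,G_k(\mathbf 1_{I_k}f).$$
Here the $k$-th term has zero components for $i>N_k$, and the $i$-th components of the sum are restricted to $s\geq t_i$.

Only the terms $k-1,k,k+1$ contribute on $I_k$, and only the $k$-th contributes to $y$ there. The commutator of $\mathcal D_i$ with a cutoff $\zeta$ is
$$\zeta''z_i+2\zeta'z_i'-2\mu_i\zeta'z_i-\zeta'\beta_ie_i.$$
So Lemma \ref{lem:inverse} gives
\begin{equation}\label{eq:G}
|Gf|_{I_k}\leq CT^{-3/8}\|f\|_*,\qquad\|f-\mathcal DGf\|_{I_k}\leq CT^{-1/2}\,T^{-3/8}\|f\|_*.
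\end{equation}
Also $\|\mathcal E\|_{I_k}\leq CT^{-1/2}$ and $\mathcal R(0)=0$.

We estimate $\mathcal R$ in $L^2(I_k\times S)$, writing $|x|=|x|_{I_k}$. The linear terms $\mu_i'z_i$ and $\beta_ie_i'$ have norm at most $CT^{-1/2}|x|$. For $|x|\leq T^{-1/4}$, the other terms are bounded by
\begin{align*}
&C\|\beta_i\|_{H^1}\bigl(\|\beta_i\|_{H^1}+\sup(\|z_i\|+\|z_i'\|)\bigr)\\
&\qquad+C\|y\|_{L^\infty}\bigl(\|z_i\|_{H^2}+\|y\|_{L^2}\bigr)\leq CT^{1/4}|x|^2.
\end{align*}
Since $L$ is smooth in $y$, the same product estimates apply to differences. Thus, for $|x|,|\tilde x|\leq T^{-1/4}$,
\begin{equation}\label{eq:R}
\|\mathcal R(x)-\mathcal R(\tilde x)\|_{I_k}\leq C\bigl(T^{-1/2}+T^{1/4}(|x|+|\tilde x|)\bigr)|x-\tilde x|.
\end{equation}

Define $\Phi(f)=f-\mathcal DGf-\mathcal E-\mathcal R(Gf)$ on the closed unit ball of $\mathscr B$. By \eqref{eq:G} and \eqref{eq:R},
\begin{gather*}
T^{3/8}\|\Phi(0)\|_{I_k}\leq CT^{-1/8},\\
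T^{3/8}\|\Phi(f)-\Phi(\hat f)\|_{I_k}\leq CT^{-1/8}\|f-\hat f\|_*.
\end{gather*}
As the itinerary is slow, $CT^{-1/8}\leq\frac12$ for every $k$. So $\Phi$ is a contraction of the unit ball. If $f$ is its fixed point, then $x=Gf$ solves \eqref{eq:system} for all $i$. By \eqref{eq:G}, on $I_k$ we have
$$|q_k|\leq CT^{-5/8}\leq T^{-1/2},\qquad|\beta_i|+\|z_i\|+\|z_i'\|\leq CT^{-1/8}.$$
This gives \eqref{eq:Y}.
\end{proof}

\subsection{Counting entire harmonic functions}
Let $g$ be the metric \eqref{eq:g} with the $q_k$ of Proposition \ref{prop:decay}. By Lemma \ref{lem:Ricci} it has nonnegative Ricci curvature.

\begin{prop}\label{prop:count}
Suppose that for every $i\geq1$ there is $b_i\in(0,\infty]$ with
\begin{equation}\label{eq:avg}
\lim_{s\to\infty}\frac1s\int_{t_i}^s\mu_i=\kappa+ab_i.
\end{equation}
Then $h_d=\#\{i\mid b_i<d\}$ for every $d>0$ that is not one of the $b_i$.
\end{prop}

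\begin{proof}
Let $u$ be harmonic on a ball centered at $p$, or on all of $\R^n$. Its mean $\bar u(s)$ over the slices is bounded near $p$ and satisfies $(e^{(m-1)w}\bar u')'=0$. So $\bar u\equiv u(p)$. Assume $u(p)=0$, and put
$$U=e^{(m-1)w/2}u,\qquad F=\langle U,U'\rangle,\qquad\ell_i(u)=\langle U',Y_i\rangle-\langle U,Y_i'\rangle.$$
By \eqref{eq:U}, $\ell_i(u)$ does not depend on $s\geq t_i$. The divergence theorem gives $\langle u,u'\rangle\geq0$. Hence
\begin{equation}\label{eq:F}
F\geq\kappa\|U\|^2,\qquad F'=\|U'\|^2+\langle(L+V)U,U\rangle.
\end{equation}

We first derive a differential inequality for $F$. On $I_k$ and for $i\leq N$, \eqref{eq:Y} gives
$$|\langle U'+\mu_iU,e_i\rangle-e^{\phi_i}\ell_i(u)|\leq CT^{-1/8}(F')^{1/2}.$$
Also $4\mu_i\langle U,e_i\rangle\langle U',e_i\rangle\leq\langle U'+\mu_iU,e_i\rangle^2$. Summing over $i$, we obtain
\begin{equation}\label{eq:F1}
F\leq\frac1{2\kappa}\sum_{i\leq N}e^{2\phi_i}\ell_i(u)^2+CT^{-1/4}F'+\|(1-\Pi)U\|\,\|U'\|.
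\end{equation}
Since $\bar L\leq2L$, we have $\|(1-\Pi)U\|^2\leq2F'/\lambda_{N+1}(\bar\sigma_s)$. By \eqref{eq:inX} and Proposition \ref{prop:Weyl}, $\inf_{I_k}\lambda_{N_k+1}(\bar\sigma_s)\to\infty$. Therefore
\begin{equation}\label{eq:F2}
F\leq\frac1{2\kappa}\sum_{i\leq N_k}e^{2\phi_i}\ell_i(u)^2+\epsilon_kF'\qquad\text{on }I_k,
\end{equation}
where $\epsilon_k\to0$ and $\epsilon_k$ does not depend on $u$. Note also that $\phi_i(s)/s\to\kappa+ab_i$, because $\beta_i\to0$. Put $b=\kappa+ad$.

\emph{Upper bound.}
Let $u\in\mathcal H_d$. By the gradient estimate, $\|U\|+\|U'\|\leq e^{(b+o(1))s}$. By \eqref{eq:Y},
$$|\ell_i(u)|\leq T^{1/100}e^{-\phi_i}(\|U\|+\|U'\|).$$
Letting $s\to\infty$ shows that $\ell_i(u)=0$ whenever $b_i>d$.

Suppose that $\ell_i(u)=0$ also whenever $b_i<d$. Then \eqref{eq:F2} gives $F'\geq4bF$ for large $s$. The function $e^{-4bs}F$ is then nonnegative, eventually nondecreasing, and tends to zero. So $F=0$ for large $s$, and $u=0$ by \eqref{eq:F} and the maximum principle. Thus $u\mapsto(\ell_i(u))_{b_i<d}$ is injective on $\mathcal H_d$.

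\emph{Lower bound.}
Let $t$ be the right endpoint of $I_k$. Consider the $N$-dimensional space of harmonic functions on the ball $\{s\leq t\}$ with boundary values in $\mathrm{span}\{e_1(t),\dots,e_N(t)\}$. They vanish at $p$. For these functions, the maximum principle and the boundary Schauder estimate on $[t-1,t]\times S$ give
$$F'(t)\leq C\|U(t)\|^2\leq CF(t).$$
The last term of \eqref{eq:F1} vanishes at $t$. As $T$ is large, we get
\begin{equation}\label{eq:F3}
F(t)\leq\frac1\kappa\sum_{j\leq N}e^{2\phi_j(t)}\ell_j(u)^2.
\end{equation}
So $(\ell_1,\dots,\ell_N)$ is injective on this space, and hence bijective onto $\R^N$.

Fix $i$ with $b_i<d$. For large $k$, let $u^k$ be the element of this space with $\ell_i(u^k)=1$ and $\ell_j(u^k)=0$ for the other $j\leq N_k$. There is $C_1$ with $e^{2\phi_i(s)}\leq\kappa C_1e^{2bs}$ for all $s\geq t_i$. By \eqref{eq:F2} and \eqref{eq:F3}, there is $\bar s$, independent of $k$, such that the function $F$ of $u^k$ satisfies
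$$F\leq C_1e^{2bs}+\frac{F'}{4b}\quad\text{on }[\bar s,t],\qquad F(t)\leq C_1e^{2bt}.$$
Thus $(e^{-4bs}F)'\geq-4bC_1e^{-2bs}$. Integrating from $s$ to $t$ gives $F(s)\leq3C_1e^{2bs}$ on $[\bar s,t]$.

Since $w(s)\geq as$ for $s\geq0$, \eqref{eq:F} now gives $\|u^k(s)\|\leq C_2r^d$ on $[\bar s,t]$, with $C_2$ independent of $k$. By elliptic estimates and the maximum principle, a subsequence of $u^k$ converges locally smoothly to an entire harmonic function $u_i$. It satisfies the same bound for $s\geq\bar s$, and $u_i(p)=0$. The mean value inequality gives $u_i\in\mathcal H_d$. Finally, $\ell_i(u_i)=1$ and $\ell_j(u_i)=0$ for $j\neq i$, so the functions $u_i$ are linearly independent.
\end{proof}

\section{Completion of the proofs}\label{s6}

Let $0<\alpha<\omega_n$. Put $\gamma(\lambda)=(\sqrt{\lambda+\kappa^2}-\kappa)/a$ and $\gamma_i=\gamma(\lambda_i(\sigma_*))$. These are the numbers $\gamma_i(X)$ of $X=(S,a^2\sigma_*)$, so
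\begin{equation}\label{eq:gamma}
\gamma_i\sim(i/W)^{1/m}.
\end{equation}
The next proposition is a converse to Lemma \ref{lem:det}.

\begin{prop}\label{prop:realize}
Let $j_1\geq j_0$, and let $(b_i)_{i\geq j_1}$ be a nondecreasing sequence in $(0,\infty]$ with
\begin{equation}\label{eq:major}
\sum_{i=j_1}^kb_i\geq\sum_{i=j_1}^k\gamma_i\qquad\text{for all }k\geq j_1.
\end{equation}
Put $b_i=\gamma_i$ for $1\leq i<j_1$. Then $\R^n$ has a complete smooth metric with nonnegative Ricci curvature and asymptotic volume ratio $\alpha$ such that $h_d=\#\{i\mid b_i<d\}$ for every $d>0$ that is not one of the $b_i$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:count}, it suffices to find a slow itinerary satisfying \eqref{eq:avg}. For $l\geq j_1$ and $i\leq l$ put $b_i^l=\min(b_i,\gamma_l)$. Then $b_i^l\to b_i$ as $l\to\infty$. The numbers $b_i^l$ still satisfy \eqref{eq:major} for $k\leq l$, since the truncated terms come last and are at least $\gamma_i$.

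We claim that $(b_i^l)_{j_1\leq i\leq l}$ lies in the closed convex hull of the vectors $(\gamma_{\pi(i)})_{j_1\leq i\leq l}$, where $\pi$ ranges over the finitely supported permutations of $\{j_1,j_1+1,\dots\}$. Otherwise there are numbers $c_i$ with
$$\sum c_ib_i^l<\inf_\pi\sum c_i\gamma_{\pi(i)}.$$
Since $\gamma_j\to\infty$, all $c_i$ are nonnegative. Let $c_i^*$ be their nonincreasing rearrangement. The rearrangement inequality and summation by parts in \eqref{eq:major} give
$$\sum c_ib_i^l\geq\sum c_i^*b_i^l\geq\sum c_i^*\gamma_i\geq\inf_\pi\sum c_i\gamma_{\pi(i)}.$$
This contradiction proves the claim. So there are permutations $\pi_1,\dots,\pi_R$, fixing each $i<j_1$ and not necessarily distinct, with
$$\Bigl|\frac1R\sum_{\rho=1}^R\gamma_{\pi_\rho(i)}-b_i^l\Bigr|<\frac1l\qquad\text{for }i\leq l.$$
Choose $N(l)\geq l$, increasing in $l$, so that they are supported in $[j_1,N(l)]$.

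We form a finite sequence $\mathbf w_l$ of $N(l)$-loops. Adjacent transpositions generate the permutations of $[j_1,N(l)]$. So we can first bring the branch starting in position $i$ to position $\pi_1(i)$, for all $i$. Then we repeat the constant loop many times. We pass to $\pi_2$, repeat the constant loop the same number of times, and so on. At the end we return every branch to its starting position. Give each loop unit time. If the number of repetitions is large, then for each $i\leq l$ the mean over $\mathbf w_l$ of $\gamma(\lambda)$, along the branch starting in position $i$, is within $1/l$ of $b_i^l$.

We have $T_{k+1}/T_k\to1$, $T_k/k^3\to0$ and $V\to\kappa^2$. So there is $\bar k_l>k_*(N(l))$ such that, if $\mathbf w_l$ is run on consecutive intervals starting with $I_k$, $k\geq\bar k_l$, then:
\begin{enumerate}
\item for $i\leq l$, the mean in $s$ of $(\lambda+V)^{1/2}$ along the branch starting in position $i$ is within $2/l$ of $\kappa+ab_i^l$;
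\item the total length of these intervals, multiplied by $1+\max(\lambda_{N(l)}+V)^{1/2}$, is at most $k^3/l$.
\end{enumerate}

Start with $\mathbf w_{j_1}$ at $k_0=\bar k_{j_1}$. Run each $\mathbf w_l$ at least once, repeat it until the index exceeds $\bar k_{l+1}$, and then go on to $\mathbf w_{l+1}$. This itinerary is slow. At the start of each run, every branch $e_i$ already defined is in position $i$. By (1), the means of $\mu_i$ over successive runs tend to $\kappa+ab_i$. So \eqref{eq:avg} holds along the endpoints of the runs, and by (2) it holds for all $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Liouville}]
Apply Proposition \ref{prop:realize} with $j_1=j_0$ and $b_i=\infty$ for $i\geq j_0$. Then $h_d\leq j_0-1$ for all $d$. By Lemma \ref{lem:gaps}, we may take $j_0=1$ when $\alpha\leq\alpha_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Write $\Sigma_H(d)=\sum_{i=1}^dH_{i-1}$. For $k\geq1$ put $d(k)=\lceil(k/W)^{1/m}\rceil$. By \eqref{eq:gamma}, there is a function $\varrho(d)=o(d^n)$, independent of $H$, such that
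\begin{equation}\label{eq:rho}
kd-\frac k2-\sum_{i=1}^k\gamma_i\geq\frac{Wd^n}n-\varrho(d)+d\qquad\text{when }d=d(k).
\end{equation}

Suppose first that
\begin{equation}\label{eq:room}
H_d\to\infty,\qquad\Sigma_H(d)\leq\frac{Wd^n}n-\varrho(d)\quad\text{for all large }d.
\end{equation}
This holds if \eqref{eq:H} is strict and $H_d\to\infty$. Let $d_i$ now be the least integer $d\geq0$ with $H_d\geq i$. As in \eqref{eq:Sigma}, $\sum_{i=1}^kd_i\geq kd-\Sigma_H(d)$ for all $k$ and $d$. By \eqref{eq:rho} and \eqref{eq:room}, for large $k$,
$$\Theta_k:=\sum_{i=1}^k\bigl(d_i-\tfrac12-\gamma_i\bigr)\geq d(k).$$
So $\Theta_k$ attains its minimum over $k\geq j_0-1$ at some index $j_1-1$. The numbers $b_i=d_i-\frac12$, $i\geq j_1$, then satisfy \eqref{eq:major}. For the metric of Proposition \ref{prop:realize} and all large integers $d$,
$$h_d=\#\{i\mid d_i\leq d\}=H_d.$$

In general, $dH_d\leq\Sigma_H(2d)$ shows that $H_d=O(d^m)$. Put
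$$\tilde H_d=\lfloor(1-\epsilon_d)H_d\rfloor+d,$$
where $\epsilon_d\in[0,1]$ decreases to $0$. This sequence is nondecreasing and unbounded, and $\tilde H_d=H_d+o(d^m)$ because $m\geq2$. Moreover,
$$\Sigma_{\tilde H}(d)\leq(1-\epsilon_d)\Sigma_H(d)+d^2.$$
By \eqref{eq:H}, $\tilde H$ satisfies \eqref{eq:room} if $\epsilon_d$ decreases slowly enough. The first case, applied to $\tilde H$, finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pairs}]
By \eqref{eq:CM}, $\theta_+$ is finite. If $\theta_+\leq1$, then \eqref{eq:pairs} follows from $\theta_-\leq\theta_+$. Let $\theta_+>1$, and take integers $D\to\infty$ with $h_D/(WD^m)\to\theta_+$. For fixed $x\geq1$, the monotonicity of $h_d$ gives
$$\sum_{i=1}^{\lfloor xD\rfloor}h_{i-1}\geq WD^n\Bigl(\frac{\theta_-}n+(x-1)\theta_+-o(1)\Bigr).$$
By \eqref{eq:main}, $\theta_-+n(x-1)\theta_+\leq x^n$. The choice $x=\theta_+^{1/m}$ gives \eqref{eq:pairs}.

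Conversely, let $0\leq\theta_-\leq\theta_+$ satisfy \eqref{eq:pairs}. For $d\geq1$ let $D=D(d)$ be the largest factorial not exceeding $d$. Put $H_0=0$ and
$$H_d=\lfloor W\max(\theta_-d^m,\theta_+D^m)\rfloor.$$
The lower and upper limits of $H_d/(Wd^m)$ are $\theta_-$ and $\theta_+$. By Theorem \ref{thm:main}(2), it remains to check \eqref{eq:H}. This is clear if $\theta_+\leq1$. If $\theta_+>1$, then $\theta_-<1$ by \eqref{eq:pairs}. With $x=d/D$ we have
$$\frac{\Sigma_H(d)}{WD^n}\leq\Psi(x)+o(1),\qquad\Psi(x)=\frac{\theta_-}n+\int_1^x\max(\theta_-t^m,\theta_+)\,dt.$$
The function $x^n/n-\Psi(x)$ attains its minimum over $x\geq1$ at $x=\theta_+^{1/m}$. The minimum is $(n\theta_+-m\theta_+^{n/m}-\theta_-)/n\geq0$. So \eqref{eq:H} holds.

Finally, \eqref{eq:pairs} and $\theta_-\geq0$ give $\theta_+\leq(n/m)^m$, which is \eqref{eq:limsup}. The pair $(0,(n/m)^m)$ gives equality.
\end{proof}

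\begin{rem}\label{rem:uniform}
The constant in \eqref{eq:uniform} depends only on $n$, $\alpha$ and $\epsilon$. Apply \eqref{eq:uniform} at $\tilde d=\lceil nd/m\rceil$, and use $(\tilde d-d)h_d\leq\sum_{i=1}^{\tilde d}h_{i-1}$. This gives
$$h_d(M)\leq\Bigl(\Bigl(\frac n{n-1}\Bigr)^{n-1}+o(1)\Bigr)Wd^{n-1},$$
uniformly over all $M$ with given $n$ and $\alpha>0$. For $n=3$ and $v=\alpha/\omega_3$, the right side is $(\frac94v+o(1))d^2$. So the theorem of \cite{O2} cannot hold for any $c>9v/4$, even though its metric may depend on $d$.
\end{rem}

\begin{rem}
We have not determined the largest value of $\alpha_n$ for which Theorem \ref{thm:Liouville} holds. The proof works for every $\alpha$ such that each equality $\lambda_j=\lambda_{j+1}$, $j\geq1$, occurs somewhere in $\mathcal U$.
\end{rem}

\end{document}
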